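# Preparing fractional Chern insulators with bounded hopping from a golden-ratio thin-torus limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hopping anisotropy can emulate the thin-torus limit of a fractional Chern insulator. In the existing proposal, the hopping amplitude must grow as the fourth power of the system width, and the Kapit–Mueller model is excluded by a closing band gap. We show that both obstacles disappear when the anisotropy axis has golden-ratio slope. For hard-core bosons at fixed flux per plaquette, we construct a path with bounded hopping amplitudes from a ladder of fixed width to an $L\times L$ torus. We prove that its many-body gap is independent of $L$, without band projection. The ladder state can in turn be grown from a charge density wave. The resulting preparation of the $\nu=1/2$ Laughlin state uses no measurements. It takes polylogarithmic time with sparse long-range couplings, or depth $O(L)$ with nearest-neighbour gates.

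## I. Introduction

Adiabatic schemes for fractional Chern insulators (FCIs) usually rely on a finite-size gap at a phase transition. Michen, Repellin and Budich [1] proposed to avoid this by using hopping anisotropy to imitate a thin torus, where the Laughlin state becomes a charge density wave (CDW). Their evidence consists of perturbation theory and exact diagonalization, and their scheme has three limitations:

- For $N_x$ coupled wires, the hopping must reach $J/E_R\propto N_x^4$.
- Their Harper–Hofstadter analysis requires flux $\phi=1/N_x$ and gives a thin-torus gap of about $U\phi/4$.
- In their anisotropic Kapit–Mueller (KM) model [2], the band gap closes before the CDW is reached.

Laughlin gaps have since been proved in the continuum. For fermions, there are results on the sphere and plane [3,4], in deformed Landau levels [5], and on thin tori [6]. For bosons, Seidel and Tang report gaps on the plane and on infinite cylinders [7]. Other preparation schemes for chiral states include sequential adiabatic generation [8], quasi-local renormalization circuits [9], and optimal local protocols for the tenfold way [10].

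Here we remove the growth of the hopping amplitude and prove bounds on the total preparation time. Squeezing along a lattice axis makes the effective lattice degenerate, whereas squeezing along a badly approximable direction does not. This geometric fact is the simplest case of Dani's correspondence [11]. The resulting path can be viewed as a sequence of Dehn twists, which were implemented for exactly solvable codes in Ref. [12].

Section II reviews the model. Section III states the result and gives the construction, and Sec. IV discusses its scope. The appendices prove the estimates used.

## II. Synopsis of the anisotropic Kapit–Mueller model

A *shape* is a real-linear map $x\mapsto\zeta_x$ from $\mathbb Z^2$ to $\mathbb C$ with determinant one. Hard-core bosons hop according to

$$
H=\sum_{x,y}K_{xy}b_x^\dagger b_y,\qquad 
K_{xy}=G(x-y)\,e^{-\frac\pi2(1-\phi)|\zeta_x-\zeta_y|^2+i\pi\phi\,\mathrm{Im}(\zeta_x\bar\zeta_y)}, \tag{1}
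$$

where $G(x)=(-1)^{x_1+x_2+x_1x_2}$. The phases do not depend on the shape. The form of Eq. (1) is unchanged by an $SL_2(\mathbb Z)$ relabelling of the sites.

We impose magnetoperiodic boundary conditions on a torus $\mathbb Z^2/\Lambda$ with $M$ sites, and take $N=\phi M/2$ particles. By Perelomov's sum rule, $K$ annihilates the lowest Landau level (LLL) functions $f(\zeta)e^{-\pi\phi|\zeta|^2/2}$ sampled on the lattice [2,13]. The $N$-particle LLL functions that vanish when two particles coincide form a two-dimensional space [14], the *Laughlin doublet*.

We call a shape *regular* if $|\zeta_x|\ge1/\sqrt6$ for all $x\ne0$. The *circumference* is the minimum of $|\zeta_\lambda|$ over nonzero $\lambda\in\Lambda$. The path of Ref. [1], $\zeta_x=\alpha x_1+ix_2/\alpha$, ceases to be regular as $\alpha\to0$.

## III. Fractional Chern insulators from a golden-ratio thin-torus limit

### A. Roadmap

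Fix $\phi=1/q$ with $q$ a multiple of 8. Fix $\rho\in\frac14+\mathbb N$ and set $\ell=2q\rho$. With $F_k$ the Fibonacci numbers, define

$$
v=(F_k,F_{k+1}),\qquad v^\perp=(F_{k+1},-F_k),\qquad D=|v|^2=F_{2k+1}.
$$

The target is the tilted square torus $\Lambda=\ell(\mathbb Zv+\mathbb Zv^\perp)$, of side $L=\ell\sqrt D$. In another basis, the same sites form a periodic $\ell\times\ell D$ ladder with $\rho$ particles per row. We choose the boundary twists to be periodic in the ladder gauge of Appendix D.

**Theorem.** *Take $q$, and then $\rho$, sufficiently large. There are constants $C,p,\Delta>0$, independent of $L$, for which the following hold for all large $L$ and $0<\delta<1/2$.*

*(a) A path of Hamiltonians (1) connects the ladder to the isotropic square torus. Along it, $\sum_y|K_{xy}|\le C$, the ground space is the Laughlin doublet, and the gap is at least $\Delta$.*

*(b) Following this path for a time $C\ln^p(N/\delta)$ takes any state of the initial doublet to within distance $\delta$ of the final doublet.*

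*(c) The ladder doublet can be reached to within $\delta$ from a CDW Fock state in time $C\ln^p(N/\delta)$. This uses couplings of bounded strength and $O(N)$ ancilla qubits.*

*(d) If $1/\delta$ is at most polynomial in $N$, the whole preparation can be done in depth $O(L)$ with nearest-neighbour gates on a square grid of $O(L^2)$ qubits.*

Below, $C$ and $c$ denote positive constants independent of system size.

### B. The squeezing path

Consider the shapes

$$
\zeta_x(s)=\frac{e^{s}\,x\cdot v^\perp+i\,e^{-s}\,x\cdot v}{\sqrt D},\qquad 0\le s\le s_*=\tfrac12\ln D. \tag{2}
$$

At $s=0$ the model is isotropic. The circumference is $Le^{-s}\ge\ell$.

Every shape in Eq. (2) is regular. To see this, let $\tau=(1+\sqrt5)/2$ and $v_i=(F_i,F_{i+1})$. The Fibonacci identities give

$$
v_i\cdot v=F_{i+k+1},\qquad |v_i\cdot v^\perp|=F_{k-i}.
$$

We also have $F_n\le\tau^{n-1}$ and $\tau^{2k-1}\le D\le\tau^{2k}$. Choose $0\le j<k$ with $\tau^j\le e^s\le\tau^{j+1}$. For $i=j,j+1$,

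$$
|\zeta_{v_i}(s)|^2\le\frac{\tau^{2k}+\tau^{2k+2}}{\tau^{2k-1}}=\tau+\tau^3<6.
$$

The vectors $v_j,v_{j+1}$ form a basis of $\mathbb Z^2$. Any nonzero lattice vector $x$ therefore spans an area of at least one with one of them. Since shapes preserve area, $|\zeta_x|\ge1/\sqrt6$.

Now pick $u\in\mathbb Z^2$ with $u\cdot v^\perp=1$ and $|u\cdot v|\le D/2$. At $s=s_*$, the site $yu+xv$ lies at

$$
\zeta=y+i(x+\theta y),\qquad \theta=u\cdot v/D .
$$

Reducing $\theta$ to zero keeps the shape regular and the circumference equal to $\ell$. Since $\Lambda$ is also generated by $\ell v$ and $\ell Du$, the endpoint is the $\ell\times\ell D$ ladder. Our path is this one, traversed backwards.

### C. The many-body gap

**Lemma 1.** *For every sufficiently small $\phi$ there are $\ell_0,\Delta>0$ with the following property. For every regular shape and every torus of circumference at least $\ell_0$, we have $H\ge0$, the kernel of $H$ is the Laughlin doublet, and the gap is at least $\Delta$.*

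The proof is in Appendices A and B. Regularity also bounds the Gaussian sum $\sum_y|K_{xy}|$. Together with Sec. III B, this proves part (a).

### D. The adiabatic time

The next lemma is a quantitative form of the expansion of Bachmann, De Roeck and Fraas [15]. It is proved in Appendix C.

**Lemma 2.** *Consider $M$ qubits with a metric whose balls of radius $r$ contain at most $C(1+r)^2$ sites. For $s\in[0,1]$, let $H(s)=\sum_{x,r}H_{x,r}(s)$ conserve particle number, with $H_{x,r}$ supported in the ball of radius $r$ about $x$ and*

$$
\|\partial_s^jH_{x,r}\|\le C^{j+1}(j!)^2e^{-cr}.
$$

*Assume that all derivatives vanish at both endpoints. Assume also that, in a fixed number sector, the two lowest levels are separated from the rest by a gap of at least $c$. Then a ramp of duration $C\ln^p(M/\delta)$ follows these two levels with error at most $\delta$.*

Divide the path into $O(\ln L)$ segments of at most unit length in $s$ or $\theta$. On each segment, measure distances with its initial shape. The hopping is analytic in the path parameter and has uniform Gaussian decay in this metric.

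Traverse each segment with a Gevrey-2 switching function that is flat at both ends. Applying Lemma 2 with error $\delta/(C\ln L)$ per segment proves part (b).

### E. Growing the ladder

Call four consecutive rows a *cell*. It holds $4\rho$ particles on average, which is an odd integer. Let $\sigma_0$ be the cell pattern with all of these particles in the first row, at $x=0,\pm1,\dots,\pm(4\rho-1)/2$ modulo $\ell$. Let $H_n$ be the ladder Hamiltonian on a ring of $n$ cells.

**Lemma 3.** *For $n\ge n_0$ there is a bounded diagonal operator $X$ on $n+1$ cells, exponentially localized near one cell, with the following property. Its matrix from (doublet of $H_n$)$\,\otimes|\sigma_0\rangle$ to the doublet of $H_{n+1}$ has both singular values $m_1,m_2\ge c$.*

Appendix D constructs $X$. To insert a cell, add an ancilla qubit and set

$$
\begin{aligned}
H^{(0)}&=H_n+1-|\sigma_0\rangle\langle\sigma_0|,\\
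H(\vartheta)&=|0\rangle\langle0|\,H^{(0)}+|1\rangle\langle1|\,H_{n+1}
+\lambda\big[-\cos\vartheta\,\sigma^z+\sin\vartheta\,(|1\rangle\langle0|X+\mathrm{h.c.})\big].
\end{aligned} \tag{3}
$$

At $\lambda=0$, Lemma 1 gives a four-dimensional kernel with a uniform gap above it. For a small fixed $\lambda$, these four levels become

$$
\pm\lambda\sqrt{\cos^2\vartheta+m_i^2\sin^2\vartheta}+O(\lambda^2).
$$

The lowest two therefore stay isolated. By Lemma 2, sweeping $\vartheta$ from $0$ to $\pi$ in a polylogarithmic time $T$ turns the $n$-cell doublet into the $(n+1)$-cell doublet.

Insertions can be run in parallel, as in Ref. [16]. If $U$ is the sweep, then $Ue^{iTH^{(0)}}$ acts on the initial ground states exactly as $U$ does. The difference $H(\vartheta)-H^{(0)}$ is localized at the new cell. By the Lieb–Robinson bound [17], both factors can therefore be restricted to a window of polylogarithmic length, with error $\delta/(CN)$.

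Operations in disjoint windows commute, so applying them simultaneously equals applying them in sequence. Polylogarithmically many rounds then double the ring. While the ring is shorter than a window, we insert cells one at a time.

Start with every cell in the pattern $\sigma_0$, and prepare an $n_0$-cell Laughlin state with a fixed finite circuit. After $O(\ln N)$ doublings, the last one possibly partial, the ladder is complete. This proves part (c).

### F. Nearest-neighbour implementation

Order the sites by row and spread them evenly along a closed Hilbert curve on the grid. Any $m$ consecutive sites lie in a square of side $O(\sqrt m)$. For disjoint stretches of comparable length, these squares have bounded overlap. Any permutation within a square can be routed in depth proportional to its side [18].

Consider one segment from Sec. III D, with circumference of order $w$. Truncate the hopping at polylogarithmic range, apply the block decomposition of Ref. [19], and use high-order product formulas within blocks. This gives a circuit whose depth and light-cone radius, in the effective metric, are at most $R=N^{o(1)}$.

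Grouping gates by light cones turns this circuit into two layers of operations. Each operation acts on an annulus of length $O(\max(w,R))$, which is a consecutive stretch of sites at every stage of the path.

If $w\ge R$, an annulus has $O(w^2)$ sites and can be folded flat with bounded distortion. We route it into this layout, run its circuit, and route it back. The cost is $O(w)+\mathrm{poly}(R)$. If $w<R$, routing each gate layer separately costs $\mathrm{poly}(R)$ in total.

The circumferences form a geometric sequence ending at $L$. Their sum is $O(L)$, so the squeezing stage has depth $O(L)$.

During growth, keep the $n$-cell ring in a square of side $O(\sqrt n)$. Each doubling needs one rerouting, of depth $O(\sqrt n)$, and local operations of depth $N^{o(1)}$. The operator $X$ in Eq. (3) is an explicit function of the occupations, so it can be evaluated reversibly within each window. These costs also sum to $O(L)$.

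A final routing of depth $O(L)$ puts the sites in their target positions. This proves part (d).

## IV. Summary and outlook

The size-dependent part of the thin-torus path can be traversed with bounded hopping at fixed flux, and with a gap that is uniform in system size. The gap closing found in Ref. [1] for the KM model is avoided by changing the squeezing direction. The depth in part (d) matches the linear lower bound known for preparing topologically ordered states by local unitaries [20].

The result has three limitations.

First, hopping range replaces hopping strength as the resource. Each site has $O(1)$ dominant partners, but early in the path they lie at physical distances of order $L$. Part (d) removes this requirement at the price of linear time.

Second, we have not optimized the constants. The proof needs a small fixed flux and a wide fixed ladder.

Third, growing the ladder uses the ancilla couplings of Eq. (3). We do not prove that hopping alone can thin this ladder further into a CDW with a uniform gap. The numerics of Ref. [1] and the cylinder results reported in Ref. [7] suggest that it can.

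## Appendix A: The continuum gap on a torus

Set $z=\sqrt{\pi\phi}\,\zeta$ and $d\mu=d^2z/\pi$. The LLL field obeys $[\psi(z),\psi^\dagger(z')]=k(z,z')$, where $k$ is the planar Gaussian kernel summed over magnetic images. Define

$$
H_c=\int d\mu\,\psi^{\dagger2}\psi^2 .
$$

Here $o(1)$ denotes a quantity that vanishes as the circumference grows, uniformly in the other period, the twists and the particle number. In particular, $k(z,z)=1+o(1)$.

We show that, for large circumference and every particle number,

$$
H_c^2\ge\gamma H_c,\qquad\gamma=1/100. \tag{A1}
$$

The strategy of combining the two families (A3) and (A4) below is that of Seidel and Tang on the plane [7]. We derive them on the torus and supply explicit weights.

### 1. Three-body weights

Let $\psi_p(y)$ annihilate the periodized $p$th oscillator orbital centred at $y$. Let $B_r(y)$ annihilate a pair with zero relative angular momentum whose centre of mass is in oscillator level $r$ about $y$. Thus $B_0=\psi_0^2/\sqrt2$.

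For a state $\Psi$, put $F_r=B_r(y)\Psi$. For every $r$,

$$
E:=\langle H_c\rangle=2\int d\mu\,\|F_r\|^2,\qquad 
W:=\langle{:}H_c^2{:}\rangle=2\int d\mu\,\langle F_r,H_cF_r\rangle\ge0 .
$$

Similarly, let $C_{j,m}(y)$ annihilate such a pair together with a third particle. The third particle has angular momentum $m$ relative to the pair, and the total centre of mass is in level $j$.

As a function of $y$, the vector $C_{j,m}(y)\Psi$ lies in the $j$th Landau level for charge three. It is obtained from $j=0$ by the raising operator. Hence

$$
\nu_m=3\int d\mu\,\|C_{j,m}(y)\Psi\|^2\ge0
$$

is independent of $j$, and different levels are orthogonal. Each rotation-invariant three-body term below therefore reduces to a combination of the $\nu_m$ with the same coefficients as on the plane. All series converge, because overlaps of bounded LLL functions grow at most polynomially in the oscillator indices.

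Bose symmetry gives $\nu_1=0$, since a linear function of the relative coordinates symmetrizes to zero.

### 2. Three estimates

Let $u$ be the normalized relative coordinate within the pair, and $t$ that between the pair and the third particle. Exchanging the third particle with a member of the pair maps

$$
(u,t)\mapsto\big(\tfrac12u-\tfrac{\sqrt3}2t,\ -\tfrac{\sqrt3}2u-\tfrac12t\big).
$$

The diagonal matrix element of this exchange in the state $u^nt^m$ is

$$
f_n(m)=2^{-n}\left(-\tfrac12\right)^m\sum_j\binom nj\binom mj(-3)^j .
$$

Normal order $H_c^2$. In the term with one contraction, the image sum in $k$ unfolds one integral to the plane. In the term with two contractions, products of distinct images have Schur norm $o(1)$. Thus

$$
\langle H_c^2\rangle=(1+o(1))E+2\sum_m\left(-\tfrac12\right)^m\nu_m+W. \tag{A2}
$$

Next, replace the relative state of the extracted pair by $u^n$, evaluate one member at $y$, and put the other back. This gives the vector

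$$
O_n(y)=\sum_r\binom{r+n}{n}^{1/2}2^{-(r+n)/2}\,\psi_{r+n}^\dagger(y)F_r(y).
$$

Normal order the inequality $\int d\mu\,\|O_n\|^2\ge0$. The squared coefficients sum to two and decay exponentially, and the periodized orbitals become orthonormal at large circumference. The contraction therefore gives $(1+o(1))E$. The remaining term is the exchange just computed. For each fixed $n$,

$$
\sum_mf_n(m)\nu_m\ge-(1+o(1))E. \tag{A3}
$$

Finally, apply $n\le1+n(n-1)/2$ to the occupation of the coherent orbital at $y$. Since $B_0^\dagger B_0\le(1+o(1))H_c$ by the charge-two reproducing kernel,

$$
\|\psi_0F_p\|^2\le(1+o(1))\big(\|F_p\|^2+\langle F_p,H_cF_p\rangle\big).
$$

Each of the $p$ quanta of the pair goes into the relative mode with probability $1/3$. Integrating over $y$ gives, uniformly in $p$,

$$
\sum_mw_p(m)\nu_m\le(1+o(1))(E+W),\qquad w_p(m)=\frac23\binom pm\frac{2^{p-m}}{3^p}. \tag{A4}
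$$

### 3. The weights

Combine the inequalities (A3) with weights

$$
(\beta_2,\beta_3,\beta_4,\beta_5)=(840,600,256,64)/2500,
$$

whose sum is $0.704$. Combine the inequalities (A4) with weights

$$
\alpha_p=0.21\,\delta_{p,12}+\frac{0.072}{46}\left(\frac{45}{46}\right)^p,
$$

whose sum is $0.282$. Then

$$
w(m):=\sum_p\alpha_pw_p(m)=0.14\binom{12}m\frac{2^{12-m}}{3^{12}}+0.003\left(\frac{15}{16}\right)^m,
$$

$$
d(m):=\sum_n\beta_nf_n(m)-2\left(-\tfrac12\right)^m=\left(-\tfrac12\right)^m\frac{\Pi(m)}{2500},
$$

where

$$
\Pi(m)=-4697-2157m+4959\binom m2-4293\binom m3+2106\binom m4-486\binom m5 .
$$

We claim that $d(m)\le w(m)$ for $m\ne1$. For $m\le25$ with $m\ne1$, $d(m)$ is positive only in the following cases.

| $m$ | $\Pi(m)$ | $10^4d(m)\le$ | $10^4w(m)\ge$ |
|---|---|---|---|
| 3 | −584 | 292 | 321 |
| 4 | 1363 | 341 | 356 |
| 7 | −2408 | 76 | 85 |
| 9 | −2078 | 17 | 21 |
| 10 | 1516 | 6 | 16 |
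| 12 | 9811 | 10 | 13 |
| 15 | −54440 | 7 | 11 |
| 17 | −281270 | 9 | 10 |
| 19 | −845960 | 7 | 8 |
| 21 | −2003498 | 4 | 7 |
| 23 | −4107368 | 2 | 6 |
| 25 | −7625102 | 1 | 5 |

For $m\ge26$, pairing adjacent terms of $\Pi$ gives $-486\binom m5\le\Pi(m)\le0$. The resulting bound on $|d(m)|$ is below $2\times10^{-4}$ at $m=26$, where $w>5\times10^{-4}$. It then decreases by a factor smaller than $15/16$ at each step. This proves the claim.

Substituting into Eq. (A2) gives

$$
\langle H_c^2\rangle\ge(0.014-o(1))E+(0.718-o(1))W,
$$

which implies Eq. (A1).

## Appendix B: From the continuum to the hard-core lattice

### 1. Sampling and the band gap

The LLL projection of a plane wave has Gaussian norm in its wave vector. Poisson summation therefore gives, for LLL functions of charge one or two,

$$
\left|\frac{\phi\sum_x|f(z_x)|^2}{\int d\mu\,|f|^2}-1\right|\le\eta:=\sum_{x\ne0}e^{-\pi|\zeta_x|^2/4\phi}. \tag{B1}
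$$

For regular shapes, $\eta\to0$ uniformly as $\phi\to0$.

Since $G(x-y)=G(x)G(y)(-1)^{\mathrm{Im}(\zeta_x\bar\zeta_y)}$, the matrix $K$ is the Gram matrix of coherent states at flux $1-\phi$ in the reversed field. In particular, $K\ge0$.

Coherent states on a lattice with more than one site per flux quantum form a frame [21], with bounds that are locally uniform in the lattice [22]. Regular shapes form a compact set modulo relabelling. Hence the nonzero spectrum of $K$ is bounded below by some $\Delta_b(\phi)>0$.

The frame bounds pass to every torus by Bloch decomposition. There $K$ has rank $(1-\phi)M$, so its kernel is exactly the sampled LLL.

### 2. Changing the one-particle norm

The lattice norm differs from the continuum norm by a one-particle operator $S$. After rescaling, $1\le S\le1+\epsilon$ with $\epsilon=2\eta/(1-\eta)$. Comparing $N$-particle norms directly would lose a factor exponential in $N$. We instead use auxiliary modes, as Liu and Zhu do for fermions [5].

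Let $Z=\ker H_c$, including all particle numbers, and let $P$ project onto $Z$. Annihilation operators preserve $Z$. Let $a_i$ annihilate an orthonormal eigenbasis $\varphi_i$ of $S-1$, with eigenvalues $r_i\le\epsilon$.

We first bound the weight that creation operators move out of $Z$. Take $\Phi_i\in Z$, and set

$$
\Xi=P^\perp\sum_ia_i^\dagger\Phi_i,\qquad \Phi(z)=\sum_i\varphi_i(z)\Phi_i\in Z .
$$

A state in $Z$ has at most one particle in any coherent orbital, and $k(z,z)\le2$. Thus

$$
\gamma\|\Xi\|^2\le\langle\Xi,H_c\Xi\rangle=4\int d\mu\,\|\psi(z)\Phi(z)\|^2\le8\sum_i\|\Phi_i\|^2. \tag{B2}
$$

Introduce auxiliary bosons $c_i$, and define

$$
\iota\Psi=e^{\sum_i\sqrt{r_i}\,c_i^\dagger a_i}\,\Psi\otimes|0\rangle,\qquad Q_i=c_i-\sqrt{r_i}\,a_i .
$$

Then $\|\iota\Psi\|=\|\Psi\|_S$, and the range of $\iota$ is the common kernel of the $Q_i$. The map $\iota$ also commutes with $\psi(z)^2$.

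Let $\hat Q_i$ be the restriction of $Q_i$ to $Z$ tensored with the auxiliary Fock space. These operators commute, and

$$
[\hat Q_i,\hat Q_j^\dagger]=(1+r_i)\delta_{ij}-\sqrt{r_ir_j}\,Pa_iP^\perp a_j^\dagger P .
$$

By Eq. (B2), this matrix of operators is at least $1-\kappa$, where $\kappa=8\epsilon/\gamma$. For $\mathcal Q=\sum_i\hat Q_i^\dagger\hat Q_i$, we have

$$
\mathcal Q^2=\sum_{i,j}\hat Q_i^\dagger[\hat Q_i,\hat Q_j^\dagger]\hat Q_j+\sum_{i,j}(\hat Q_i\hat Q_j)^\dagger\hat Q_i\hat Q_j\ge(1-\kappa)\mathcal Q .
$$

The kernel of $\mathcal Q$ is $\iota Z$.

Split $\iota\Psi=\Xi_0+\Xi_1$ with $\Xi_0=P\iota\Psi$. From $Q_i\iota\Psi=0$ we get $\hat Q_i\Xi_0=\sqrt{r_i}Pa_i\Xi_1$. The adjoint of Eq. (B2) then gives $\langle\Xi_0,\mathcal Q\Xi_0\rangle\le\kappa\|\Xi_1\|^2$. Therefore

$$
\mathrm{dist}_S(\Psi,Z)^2\le\frac{\|\Xi_1\|^2}{1-\kappa}\le\frac1{\gamma-8\epsilon}\int d\mu\,\|\psi(z)^2\Psi\|_S^2 .
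$$

Undoing the rescaling of $S$ only improves this bound.

Let $\tilde b_x=\sqrt\phi\,\psi(z_x)$ be the flat-band part of $b_x$. Applying Eq. (B1) for charge two, we find that for small $\phi$ every flat-band state satisfies

$$
\sum_x\|\tilde b_x^2\Psi\|^2\ge\frac\phi{200}\,\mathrm{dist}(\Psi,Z)^2, \tag{B3}
$$

in the lattice norm.

### 3. Removing the band projection

Embed a hard-core state $\Psi$ in the bosonic Fock space. Write $b_x=\tilde b_x+d_x$ and $\mathcal N=\sum_x\|d_x\Psi\|^2$. Let $P_j$ project onto states with $j$ particles outside the flat band. Then

$$
\langle H\rangle\ge\Delta_b\mathcal N,\qquad\|\Psi-P_0\Psi\|^2\le\mathcal N .
$$

Since $b_x^2\Psi=0$,

$$
\tilde b_x^2P_0\Psi=-2P_0b_xd_x\Psi+d_x^2P_2\Psi .
$$

The state $d_x\Psi$ is hard-core, so $\|b_xd_x\Psi\|\le\|d_x\Psi\|$. Also, $\sum_x\|d_x^2P_2\Psi\|^2\le2\|P_2\Psi\|^2\le\mathcal N$. It follows that

$$
\sum_x\|\tilde b_x^2P_0\Psi\|^2\le9\mathcal N .
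$$

With Eq. (B3), this gives $\mathrm{dist}(\Psi,Z)^2\le(1+1800/\phi)\mathcal N$. Lemma 1 follows, with

$$
\Delta=\frac{\Delta_b}{1+1800/\phi}.
$$

## Appendix C: Proof of the adiabatic estimate

Let $P(s)$ be the rank-two spectral projector. Put $\varepsilon=1/T$, $\Gamma=\ln(M/\delta)$ and $m=\lceil C\Gamma\rceil$. Write $\tau_t(O)=e^{iHt}Oe^{-iHt}$.

### 1. The dressing

Let $g$ be a Gaussian probability density of variance $C\Gamma$, truncated to $|t|\le t_0=C'\Gamma$ and normalized. Define

$$
\chi(t)=-\mathrm{sgn}(t)\int_{|t|}^{t_0}g,\qquad \mathcal I(O)=\int_{-t_0}^{t_0}\chi(t)\,\tau_t(O)\,dt .
$$

Integration by parts gives

$$
O-i[H,\mathcal I(O)]=\int g(t)\tau_t(O)\,dt. \tag{C1}
$$

Because of the gap, the commutator of the right side with $P$ has norm at most $\xi\|O\|$. By choosing the constants, we can make $\xi$ any fixed power of $\delta/M$. Differentiating $[H,P]=0$ then yields

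$$
\|\dot P+i[\mathcal I(\dot H),P]\|\le C\xi M .
$$

Set $V=e^{iA}$ with $A=\sum_{n=1}^m\varepsilon^nA_n$. The dressed evolution is generated by $H_\varepsilon=V^\dagger HV-i\varepsilon V^\dagger\dot V$.

The coefficient of $\varepsilon^n$ in $H_\varepsilon-\varepsilon\mathcal I(\dot H)$ has the form $i[H,A_n]+Y_n$, where $Y_n$ involves only lower orders. Choose $A_n=-\mathcal I(Y_n)$. By Eq. (C1), each coefficient with $n\le m$ then commutes with $P$ up to $\xi\|Y_n\|$. Every $A_n$ vanishes at both endpoints.

### 2. Size of the terms

A term of order $n$ is an integral of nested commutators of $k\le2n$ factors $\tau_{t_i}(\partial_s^{j_i}H)$. Here $\sum_i j_i=n$ and $|t_i|\le t_*=2mt_0$. This follows by induction, using

$$
\partial_s\tau_t(O)=\tau_t(\dot O)+i\int_0^t[\tau_u(\dot H),\tau_t(O)]\,du .
$$

By the Lieb–Robinson bound [17], each factor is a sum of terms supported on balls. The terms of radius $r$ have norm at most $C^{j+1}(j!)^2\min(1,e^{-c(r-Ct_*)})$.

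A nested commutator vanishes unless its balls form a connected set. Once the first centre is chosen, each other centre has at most $C(1+\sum_i r_i)^2$ possible positions. Summing over radii bounds the commutator by

$$
M\,(Ckt_*)^{3k}\,C^n(n!)^2. \tag{C2}
$$

It remains to bound the total absolute weight $\mu_n$ of the commutators in $A_n$. Applying $\mathcal I$ multiplies this weight by at most $2t_0$. Differentiating multiplies it by at most $C\Gamma^3$.

Thus $\sum_n\mu_nz^n$ is majorized by the solution of

$$
\mu=B\,(e^\mu-1-\mu+ze^\mu),\qquad B=C\Gamma^4 .
$$

Iteration shows that this solution is at most $1/(4B)$ for $0\le z\le1/(16B^2)$. Hence $\mu_n\le(16B^2)^n$.

Expand the exponentials in $H_\varepsilon$ through $m$ commutators. Since the conjugations are unitary, the Taylor remainders are bounded by the norms of the next commutators. Only orders $n\le(m+2)^2$ occur. By Eq. (C2), each contributes at most $M(C\varepsilon\Gamma^{p})^n$ for an absolute exponent $p$.

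Choose $T=2C\Gamma^p$. Duhamel's formula bounds the leakage from $P$ by

$$
\int_0^1\big\|\dot P+i\varepsilon^{-1}[H_\varepsilon,P]\big\|\,ds\le CTM(2^{-m}+\xi)\le\delta .
$$

This proves Lemma 2.

## Appendix D: Inserting a cell

### 1. Height representation

Label the ladder sites by $x\in\{0,\dots,\ell-1\}$ and $y\in\mathbb Z/Y\mathbb Z$, with $Y=4n$. Use the gauge in which LLL functions are holomorphic functions of $y+ix$ times $e^{-\pi\phi y^2-2\pi i\phi xy}$. In this gauge the hopping is periodic from cell to cell.

Let a configuration $\sigma$ have particles at $(x_j,y_j)$, with $N_y$ of them in row $y$. For $a=0,1$, introduce periodic heights by

$$
h_y-h_{y-1}=N_y-\rho,\qquad h_y\in\tfrac a2-\rho(y+\tfrac12)+\mathbb Z .
$$

The Laughlin states are $\Omega^a_n(\sigma)=\sum_h\mathcal A_n(\sigma,h)$, where

$$
\mathcal A_n=\exp\Big[-\frac{2\pi}\ell\sum_yh_y^2+\frac{2\pi i}\ell\sum_jx_j(h_{y_j-1}+h_{y_j})\Big]\prod_{\rm pairs}\mathsf v(x,y). \tag{D1}
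$$

The product includes periodic images along the ring. For a pair with separation $(x,y)$,

$$
\mathsf v(x,y)=\big(1-e^{-2\pi(y+ix)/\ell}\big)^2\quad(y>0),\qquad \mathsf v(x,0)=-4\sin^2(\pi x/\ell).
$$

This is the Haldane–Rezayi function [14] in its one-dimensional plasma form (compare Ref. [23]).

To verify Eq. (D1), make the coordinates continuous. Replace $\sum h_y^2$ by $\int h^2$, where $h$ has slope $-\rho$ and unit jumps at the particles. For each particle, $(\partial_y+i\partial_x)\ln\mathcal A_n=-2\pi i\phi x$, which is the LLL condition in this gauge. The expression is continuous when particles exchange their order in $y$. It obeys the boundary conditions and has double zeros at coincidence.

### 2. Interference between height sectors is small

Let $Z_n(t)=\sum_{\sigma,h}|\mathcal A_n|^2$, with the sum restricted to $h_0\in t+\mathbb Z$. Translating by one row shifts $t$ by $-\rho\equiv-\frac14$ modulo one. All offsets differing by multiples of $\frac14$ therefore give the same value, which we call $Z_n$.

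Two height functions for the same $\sigma$ differ by a constant $t\in\frac12\mathbb Z$. The identity $h^2+(h+t)^2=2(h+t/2)^2+t^2/2$ gives

$$
\sum_{\sigma,h}|\mathcal A_n(\sigma,h)\,\mathcal A_n(\sigma,h+t)|=e^{-\pi Yt^2/\ell}Z_n. \tag{D2}
$$

Hence the Gram matrix of the two states is $Z_n[1+O(e^{-cn})]$. In particular, they span the doublet for large $n$.

### 3. Heights are tight

Use the probability measure $|\mathcal A_n|^2/Z_n$. A single periodic configuration gives $Z_n\ge e^{-CY}$.

There are at most $2^{\ell Y}$ configurations, and the pair product is at most $e^{CY}$ in modulus. Summing the remaining Gaussian over $h_0$ therefore gives

$$
\big\langle e^{(2\pi/\ell)\sum_y h_y^2}\big\rangle\le e^{CY}.
$$

Jensen's inequality and translation invariance imply $\langle h_y^2\rangle\le C$.

It follows that a given cell has the pattern $\sigma_0$ with probability at least $c$. Indeed, with probability at least $1/2$, the heights at two cuts $b$ rows to either side of the cell are bounded by a constant independent of $b$. For a sufficiently large fixed $b$, the rows between these cuts can be refilled to put $\sigma_0$ in the middle, leaving everything outside unchanged. This map has bounded multiplicity and changes weights by a bounded factor.

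### 4. The overlap

Insert $\sigma_0$ at a cut where the height is $e$. Equation (D1) gives

$$
\mathcal A_{n+1}(\sigma\oplus\sigma_0,h)=\mathcal A_n(\sigma,h)\,\mathcal R(\sigma)\,e^{i\theta_a}g(e).
$$

Here $0<g(e)\le1$ is the Gaussian weight of the four new heights. The phase $\theta_a$ does not depend on $e$ within a sector, because the positions in $\sigma_0$ sum to a multiple of $\ell$.

The factor $\mathcal R$ is the ratio of the pair products. It satisfies $c\le|\mathcal R|\le C$, and its dependence on occupations decays exponentially away from the cut.

Define

$$
X=\sum_\sigma\overline{\mathcal R(\sigma)}^{\,-1}\,|\sigma\oplus\sigma_0\rangle\langle\sigma\oplus\sigma_0| .
$$

By Eq. (D2),

$$
\langle\Omega_{n+1}^{a'}|X|\Omega_n^a\otimes\sigma_0\rangle
=Z_n\big[\delta_{aa'}e^{-i\theta_a}\langle g\rangle_a+O(e^{-cn})\big].
$$

Tightness of the heights gives $\langle g\rangle_a\ge c$. The lower bound on the probability of $\sigma_0$, together with the upper bounds on $g$ and $|\mathcal R|$, gives $Z_{n+1}\le CZ_n$.

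After normalizing both doublets, both singular values are therefore bounded below for $n\ge n_0$. This proves Lemma 3.
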